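\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3.2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainresult}{Main result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\dR}{\widehat{\mathcal R}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathscr H}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
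\newcommand{\bX}{\mathbf X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1.}}

\title[Haag Duality for Strings and Emergent Gauge Groups]{Haag Duality for Strings and Emergent Gauge Groups in Gapped Quantum Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haag duality is the hypothesis that turns the superselection sectors of a ground state into a theory of particles, with fusion rules and statistics. Beyond one dimension it has been verified for solvable spin models and under entanglement axioms. In three or more dimensions a derivation from the spectral gap meets a basic obstacle, since the area law is not known there.
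In this work we show that the duality needed for point-like excitations requires no area law. For every periodic gapped ground state of a finite-range interaction, in every dimension, we prove that the commutant of the algebra outside a thin semi-infinite string is contained in the algebra of a slightly thicker string. We deduce that in dimension $d\ge3$ the sectors localizable along strings form a symmetric $C^*$-tensor category, which is an invariant of the phase. Hence the charges that have antiparticles are bosons or fermions, and they are classified by the representations of a compact gauge group determined by the phase.
\end{abstract}

\maketitle

\section{Introduction}

Doplicher, Haag and Roberts showed that the charges of a relativistic quantum field theory, together with their fusion and statistics, are encoded in the vacuum representation of its observables \cite{DHR}. Buchholz and Fredenhagen extended this analysis to charges attached to strings that run to infinity \cite{BF}. In three space dimensions such charges have permutation statistics, and by the theorem of Doplicher and Roberts they are the charges of a compact gauge group \cite{DR}. The starting point of all this is Haag duality: an operator that commutes with the observables outside a region belongs to the algebra of that region.

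For quantum spin systems, Haag duality holds in gapped chains \cite{Matsui}. In two dimensions it was proved for cones in the toric code by Naaijkens \cite{Naaijkens}, and in abelian quantum double models by Fiedler and Naaijkens \cite{FN}. Ogata introduced an approximate version that is stable within a phase and still yields a braided category of anyons \cite{Ogata}. It is equivalent to asking that the commutant of the exterior of a cone lie in the algebra of every wider cone \cite{Almost}. Ogata, P\'erez-Garc\'ia and Ruiz-de-Alarc\'on established it for the fixed-point tensor network states built from biconnected $C^*$-weak Hopf algebras, which include the string-net models \cite{OPR}. Further proofs use reflection positivity \cite{NPW} or the entanglement bootstrap axioms \cite{KO}, and Liu and van Luijk characterized duality by the vanishing of a conditional mutual information \cite{LvL}.

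Beyond one dimension, these results start from a solvable model or from an assumption on entanglement. One would like to start from the spectral gap, which is the defining property of a gapped phase. Some homogeneity is needed, because Wallick and Wilming found that a single trapped non-abelian anyon destroys approximate duality \cite{WW}. In two dimensions an area law has recently been derived from the gap \cite{OpenAI}. In dimension $d\ge3$ no such theorem is known to us. It was therefore unclear how to obtain the sector theory of a general gapped state in the dimension of ordinary matter.

We resolve this for point-like excitations. The regions we use are \emph{strings}, whose width at distance $n$ from the origin is $n^\theta$ for a small exponent $\theta$. This is wide enough to absorb the tails of a quasi-local automorphism, and narrow enough to be controlled by the gap in any dimension.

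\begin{mainresult}[Corollary~\ref{cor:duality}]
Let $\omega$ be a periodic gapped ground state on $\Z^d$, $d\ge1$, with GNS representation $\pi$. For every rational direction $u$ and every $0<\theta\le1/(24d)$,
\[
\pi\big(\cA_{\Sigma_\theta(u)^c}\big)'\subset\pi\big(\cA_{\Sigma_{13\theta}(u)}\big)'' .
\]
\end{mainresult}

\begin{mainresult}[Theorems~\ref{thm:category} and \ref{thm:phase}]
If $d\ge3$, the point charges of $\omega$ form a symmetric $C^*$-tensor category. Those that have a conjugate form a category equivalent to $\operatorname{Rep}(G,z)$, where $G$ is a compact group and $z\in G$ is a central element with $z^2=1$ that distinguishes fermions from bosons. The category and the pair $(G,z)$ are the same for any two periodic gapped ground states related by a quasi-local automorphism.
\end{mainresult}

We assume no frustration-freeness, no gap for subsystems, and no bound on entanglement. The results also have limits. We do not prove duality for cones or an area law. We do not prove that every irreducible point charge has a conjugate; as in the relativistic theory, the group describes those that do.

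The proof has three parts. First, the gap implies that $m$ spins share only $O(m^{5/6})$ mutual information with everything beyond distance $m^{3/4}$. A long thin tube is therefore almost purified by a neighborhood much smaller than its length. Second, periodicity along the tube converts this into an approximate Markov property, and duality follows by the recovery argument of \cite{LvL}. Third, a Baire category argument shows that charge transporters are localized. After that the classical construction of \cite{DHR,BF} applies.

The first part is modeled on the collar estimates of \cite{OpenAI}. From that work we take four ideas: making the Hamiltonian terms positive by an absolute value, teleporting the region to an auxiliary system, combining cuts by operator geometric means, and moving the cuts at random. We need the estimate in every dimension and in infinite volume, so we give a complete proof. It replaces the Schur--Weyl and de Finetti analysis of \cite{OpenAI} by conditional max-entropies and a maximum principle.

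Let us fix the setting. Each site of $\Z^d$ carries the algebra $\mathrm M_q$, $q\ge2$. The quasi-local algebra of $X\subset\Z^d$ is $\cA_X$, and $\cA=\cA_{\Z^d}$. Distances are taken in the supremum norm, $X^{+r}$ is the $r$-neighborhood of $X$, and $\Lambda_r=[-r,r]^d\cap\Z^d$. For a functional $\varphi$, we write $\|\varphi\|_X$ for the norm of its restriction to $\cA_X$. Let $\Phi$ be a uniformly bounded finite-range interaction and $\delta(a)=\sum_X[\Phi(X),a]$.

\begin{definition*}
A state $\omega$ is a \emph{gapped ground state} if there is $\Delta>0$ such that
\begin{equation}\label{eq:gap}
\omega(a^*\delta(a))\ge\Delta\big(\omega(a^*a)-|\omega(a)|^2\big)\qquad\text{for all local }a .
\end{equation}
It is \emph{periodic} if it is invariant under a finite-index subgroup of the translations.
\end{definition*}

Condition \eqref{eq:gap} says that the GNS Hamiltonian has a simple ground state with a gap above it. It implies that $\omega$ is pure, and it allows other infinite-volume ground states to exist. Let $(\sH,\pi,\Omega)$ be the GNS triple. We identify $\cA$ with $\pi(\cA)$ and put
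\[
\cR(X)=\pi(\cA_X)'',\qquad \dR(X)=\pi(\cA_{X^c})'.
\]
For finite $Y$ the algebra $\cA_Y$ is a full matrix algebra, and so
\begin{equation}\label{eq:finite}
\dR(X\cup Y)=\dR(X)\vee\cA_Y,\qquad \cR(X)\cap\cA_Y'=\cR(X\setminus Y).
\end{equation}
For finite disjoint sets, $S(X)$ is the von Neumann entropy of $\omega$ on $X$ and $S(X|Y)=S(X\cup Y)-S(Y)$. By strong subadditivity, $S(X|Y)$ decreases when $Y$ grows.

Write $x=(x_1,x_\perp)\in\Z\times\Z^{d-1}$. A \emph{path} is a Lipschitz map $\gamma:\{0,1,2,\dots\}\to\R^{d-1}$ with $\gamma(0)=0$. A \emph{string} is a set of the form
\[
\Sigma_\theta(\gamma)=\{x\in\Z^d:\ x_1\ge0,\ |x_\perp-\gamma(x_1)|\le(1+x_1)^\theta\},\qquad0<\theta<1 .
\]
For the straight path $\gamma(n)=nu$ we write $\Sigma_\theta(u)$. The direction $u$ is rational if $u\in\mathbb Q^{d-1}$.

\begin{definition*}
A \emph{point charge} of $\omega$ is a representation $\lambda$ of $\cA$ whose restriction to $\cA_{\Sigma^c}$ is unitarily equivalent to that of $\pi$, for every string $\Sigma$.
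\end{definition*}

This is the usual superselection criterion with strings in place of cones. It describes an excitation whose string is invisible and can be bent at will, such as the electric charge of the toric code.

\begin{definition*}
An automorphism $\alpha$ of $\cA$ is \emph{quasi-local} if there is a decreasing function $f(r)=O(r^{-\infty})$ such that $\|[\alpha^{\pm1}(a),b]\|\le f(\dist(x,X))\|a\|\|b\|$ for all $a\in\cA_{\{x\}}$ and $b\in\cA_X$.
\end{definition*}

The spectral flows that define gapped phases are of this kind \cite{NSY}.

Section~\ref{sec:suff} reduces duality for strings to a decoupling estimate. Section~\ref{sec:finite} develops the finite-dimensional tools for that estimate, and Section~\ref{sec:gap} derives it from the gap. Section~\ref{sec:charges} treats point charges. Appendix~\ref{app} contains the construction of positive Hamiltonian terms. The letters $c,C$ denote positive constants that may change from line to line.

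\section{A sufficient condition for Haag duality for strings}\label{sec:suff}

\subsection{Duality from approximate Markov chains}

The next lemma adapts one direction of \cite[Theorem~A]{LvL} to an enlarged region.

\begin{lemma}\label{lem:recovery}
Let $\omega$ be a pure state and $X\subset X^+\subset\Z^d$. Let $F_n,M_n,N_n$ be disjoint finite sets with $N_n\cap X=\emptyset$ and $M_n\subset X^+$, such that every finite set is eventually contained in $F_n$. If
\[
\varepsilon_n:=S(F_n|M_n)+S(F_n|N_n)\longrightarrow0,
\]
then $\dR(X)\subset\cR(X^+)$.
\end{lemma}

\begin{proof}
Fix $n$ and drop the index. Factor $\sH=\sH_F\otimes\sH_M\otimes\sH_N\otimes\mathscr K$, and let $E\subset\mathscr K$ be the finite-dimensional support of the marginal of $\Omega$. Purity gives $I(F:E|M)=\varepsilon$. By the theorem of Fawzi and Renner \cite{FR}, there is a channel $\mathcal T$ from $M$ to $ME$ that maps the marginal on $FM$ to within $2\sqrt\varepsilon$, in trace norm, of the marginal on $FME$.

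Compression to $E$ followed by $\mathrm{id}_F\otimes\mathcal T^*$ is a unital completely positive map $\Psi:\cA_N'\to\cA_{F\cup M}$. It is an $\cA_F$-bimodule map, and $|\omega(\Psi(y))-\langle\Omega,y\Omega\rangle|\le2\sqrt\varepsilon\,\|y\|$.

Let $y\in\dR(X)\subset\cA_N'$. Then $\Psi(y)$ commutes with $\cA_{F\setminus X}$, so $\Psi(y)\in\cA_{(F\cap X)\cup M}\subset\cR(X^+)$. For $a,b\in\cA_F$,
\[
|\langle a\Omega,(\Psi(y)-y)b\Omega\rangle|=|\omega(\Psi(a^*yb))-\langle\Omega,a^*yb\,\Omega\rangle|\le2\sqrt\varepsilon\,\|a\|\|y\|\|b\| .
\]
Hence the bounded sequence $\Psi_n(y)$ converges weakly to $y$.
\end{proof}

\subsection{Reduction of the condition to a decoupling estimate}

\begin{assumption}\label{ass}
There is a constant $C$ such that
\begin{equation}\label{eq:dec}
S(A)+S(A|B)\le Cm^{5/6}
\end{equation}
whenever $A,B$ are disjoint finite sets with $|A|\le m$ and $A^{+\lceil m^{3/4}\rceil}\subset A\cup B$.
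\end{assumption}

For a pure state, the left-hand side is the mutual information between $A$ and the complement of $A\cup B$.

\begin{lemma}\label{lem:tube}
Let $\omega$ be a periodic pure state satisfying Assumption~\ref{ass}. Then $\dR(\Sigma_\theta(u))\subset\cR(\Sigma_{13\theta}(u))$ for all rational $u$ and $0<\theta\le1/(24d)$.
\end{lemma}

\begin{proof}
Choose an integer $k\ge1$ such that $e=(k,ku)$ is a period of $\omega$. For large $n$ put $L=n^{12}$ and $w=(2Lk)^\theta$, and consider the cells
\[
t_j=\{x:\ jk\le x_1<(j+1)k,\ |x_\perp-x_1u|\le w\}=t_0+je .
\]
Let $v=|t_0|\le Cn^{12\theta(d-1)}$, $m=Lv$ and $\ell=\lceil m^{3/4}\rceil$. For large $n$ we have $2\ell<L$. For an interval $I$ let $T_I=\bigcup_{j\in I}t_j$, and let $\widetilde T_I$ be the same tube with $w$ replaced by $w+(1+|u|)\ell$. We take
\[
F=T_{[-n,n)},\qquad M=T_{[n,2L)},\qquad N=\widetilde T_{[-2L,2L)}\setminus(F\cup M).
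\]
The sets $F$ exhaust $\Z^d$. The choice of $w$ gives $N\cap\Sigma_\theta(u)=\emptyset$. Also $M\subset\Sigma_{13\theta}(u)$ for large $n$, since $w\le(1+nk)^{13\theta}$. By Lemma~\ref{lem:recovery} it remains to estimate two conditional entropies. Put $P=T_{[0,L)}$.

\step1 The chain rule and periodicity express $S(P)$ as a sum of $L$ terms, each at least $S(t_0|T_{(0,L)})$. They express $S(F|M)$ as a sum of $2n$ terms, each at most this number. Hence
\begin{equation}\label{eq:t1}
S(F|M)\le\frac{2n}L\,S(P).
\end{equation}

\step2 Let $N_0=\widetilde T_{[-L,L)}\setminus P$ and $U=\widetilde T_{[0,L)}\setminus P$. For $-n\le j<n$, the set $N\cup T_{[-n,j)}$ contains $N_0+je$. For $0\le j<L$, the set $U\cup T_{[0,j)}$ is contained in $N_0+je$. Two applications of the chain rule give
\begin{equation}\label{eq:t2}
S(F|N)\le2n\,S(t_0|N_0)\le\frac{2n}L\,S(P|U).
\end{equation}

\step3 Let $A=T_{[\ell,L-\ell)}$. Then $A^{+\ell}\subset P\cup U$ and $|P\setminus A|=2\ell v$. Therefore
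\[
S(P)+S(P|U)\le S(A)+S\big(A\,|\,U\cup(P\setminus A)\big)+4\ell v\log q\le Cv^2L^{5/6}
\]
by \eqref{eq:dec}. Together with \eqref{eq:t1} and \eqref{eq:t2}, this yields
\[
S(F|M)+S(F|N)\le Cnv^2L^{-1/6}\le Cn^{24\theta(d-1)-1}\le Cn^{-1/d}.\qedhere
\]
\end{proof}

\section{A diffusive bound for imaginary-time evolution}\label{sec:finite}

This section is finite-dimensional. We attach an auxiliary system to each side of a collar of width $\ell$, and measure how well each can be recovered from its own side. We show that imaginary-time evolution for a time of order $\ell^2$ hardly spoils this, provided that the recovery may use part of the collar. The quadratic time scale is what allows a buffer of sublinear width in Assumption~\ref{ass}.

\subsection{Finite systems with a collar}

\begin{setting}\label{set}
Let $b,r,\ell$ be positive integers and let $V=\{A\}\cup B\cup\{E\}$ be a finite set of sites. The site $A$ has dimension $D\ge2$, the sites of $B$ have dimension $q$, and $E$ has any finite dimension. A height function satisfies $\hh(A)=0$, $\hh(B)\subset\{1,\dots,\ell\}$ and $\hh(E)=\ell+1$. Let $K=\sum_xk_x$ be a finite sum, where $0\le k_x\le1$ is supported on $V_x\subset V$. We assume that $|V_x|\le b$, that each site of $B$ lies in at most $b$ of the sets $V_x$, and that heights within one $V_x$ differ by at most $2r$.

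Let $M$ be the least power of two with $M\ge b\log_2q$, and put
\[
w=2r^2,\quad W=(2M+1)w,\quad\vartheta=\frac1{2b^2},\quad\eta=b|B|2^{-r},\quad\ell_0=\lfloor\ell/8\rfloor .
\]
We assume $W\le\ell_0$.
\end{setting}

Let $\hh_-=\hh$, $\hh_+=\ell+1-\hh$ and $V_\pm=\{\hh_\pm\le3\ell_0\}$. No support $V_x$ meets both $V_-$ and $V_+$. We add two auxiliary systems $R_-,R_+$ of dimension $D$, on which $K$ acts trivially. Vectors $f$ below belong to $\sH_V\otimes R_-\otimes R_+$. A set $X$ \emph{cuts} a set $Y$ if $Y$ meets both $X$ and its complement.

\subsection{Weights}

A \emph{weight on the side} $\pm$ is a function $Q(f)=\inf_G\langle f,Gf\rangle$, where $G$ runs over a set of positive operators supported on $V_\pm\cup R_\pm$. Weights $Q^-,Q^+$ on opposite sides have a product
\[
(Q^-*Q^+)(f)=\inf_{G_-,G_+}\langle f,G_-G_+f\rangle=\inf_{G_+}Q^-(G_+^{1/2}f)=\inf_{G_-}Q^+(G_-^{1/2}f).
\]
The last two expressions give the following rule and its mirror image.

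\begin{lemma}\label{lem:prod}
Let $T$ act trivially on $V_+\cup R_+$. If $Q_1^-(Tf)\le Q_2^-(f)$ for all $f$, then $(Q_1^-*Q^+)(Tf)\le(Q_2^-*Q^+)(f)$ for all $f$.
\end{lemma}

A geometric mean $\prod_iQ_i^{p_i}$ of weights on one side, with $p_i\ge0$ and $\sum p_i=1$, is again a weight. Indeed, it is the infimum of $\sum_ip_is_iQ_i$ over all $s_i>0$ with $\prod s_i^{p_i}=1$.

We now define particular weights on the side $-$; the other side is symmetric. For $X\subset V_-$ let
\[
\cZ(X)=\{Z>0\text{ supported on }X\cup R_-:\ \Tr_{R_-}Z\le1\}.
\]
This set is convex, increases with $X$, and contains $1/D$. Averaging over the $D^2$ Weyl operators of $R_-$ shows that its elements satisfy $Z\le D$.

Let $\mm(Z_1,\dots,Z_M)$ be obtained by iterating the operator geometric mean along a balanced binary tree. By \cite{KA}, it is monotone, jointly concave, covariant under unitaries, and homogeneous of degree $1/M$ in each variable. It is dominated by the arithmetic mean, and $\mm(Z,\dots,Z)=Z$. For a tuple $\bX=(X_1,\dots,X_M)$ of subsets of $V_-$ define
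\[
Q_\bX(f)=\inf\big\{\langle f,\mm(Z_1,\dots,Z_M)^{-1}f\rangle:\ Z_i\in\cZ(X_i)\big\}.
\]
For a constant tuple this reduces to $Q_X(f)=\inf_{Z\in\cZ(X)}\langle f,Z^{-1}f\rangle$, a variational form of the exponentiated conditional max-entropy of $R_-$ given $X$.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item $Q_\bX^{1/2}$ is a norm. It decreases when the sets $X_i$ grow, and $D^{-1}\|f\|^2\le Q_\bX(f)\le D\|f\|^2$.
\item If no $X_i$ cuts $Y\subset V$, then $Q_\bX(Tf)\le Q_\bX(f)$ for every contraction $T$ supported on $Y$.
\item Removing at most $b$ sites of $B$ from one $X_i$ increases $Q_\bX$ by a factor of at most $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $(f,Z)\mapsto\langle f,Z^{-1}f\rangle$ is jointly convex and decreasing in $Z$, and $\mm$ is concave. So $Q_\bX$ is convex. It is also homogeneous of degree two, so its square root is a seminorm. Monotonicity and the two bounds follow from the properties of $\cZ(X)$.

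(2) Conjugation by a unitary on $Y$ preserves each $\cZ(X_i)$, so such unitaries are isometries for this norm. Every contraction is a convex combination of unitaries.

(3) Let $\widetilde Z$ be the average of $Z\in\cZ(X_i)$ over the Weyl operators of the removed set $Y$. Then $\widetilde Z\in\cZ(X_i\setminus Y)$ and $Z\le q^{2b}\widetilde Z$. The mean decreases by a factor of at most $q^{2b/M}\le4$.
\end{proof}

For integers $0\le h\le2\ell_0$, let $Q^\pm_h$ be the weight of the tuple $X_i=\{\hh_\pm\le h+2iw\}$, $i=1,\dots,M$. Put
\[
\cQ_h=Q_h^-*Q_h^+,\qquad\cQ_{\max}=Q^-_{\{A\}}*Q^+_{\{E\}},\qquad\cQ_{\min}=Q^-_{V_-}*Q^+_{V_+}.
\]
Then $\cQ_{\min}\le\cQ_h\le\cQ_{\max}$. These functions are continuous. Indeed, replacing each $Z$ by $(1-\varepsilon)Z+\varepsilon/D$ shows that, up to a factor $(1-\varepsilon)^{-2}$, they are infima of bounded families of quadratic forms. They need not be convex, but they satisfy a maximum principle.

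\begin{lemma}\label{lem:max}
\begin{enumerate}
\item If $f(z)$ is an entire vector-valued function, then $\cQ_{\min}(f(0))\le\sup_{|z|=1}\cQ_{\min}(f(z))$.
\item For a unit vector $f$, $\log\cQ_{\min}(f)\ge S(R_-|V_-)_f+S(R_+|V_+)_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $s$ exceed the supremum. By compactness there are piecewise constant functions $Z_\pm(z)\in\cZ(V_\pm)$ on the circle with $\langle f,Z_-^{-1}Z_+^{-1}f\rangle\le s$. A positive matrix function that is bounded above and below has a factorization $Z_\pm=F_\pm F_\pm^*$, with $F_\pm$ and $F_\pm^{-1}$ bounded and analytic in the disc \cite{WM}. The function $F_-^{-1}F_+^{-1}f$ is bounded and analytic, with squared norm at most $s$ on the circle, hence also at $0$. Finally, $F_\pm(0)F_\pm(0)^*$ is dominated by the average of $Z_\pm$, so it belongs to $\cZ(V_\pm)$.

(2) Jensen's inequality gives $\log\langle f,Z_-^{-1}Z_+^{-1}f\rangle\ge-\langle f,(\log Z_-+\log Z_+)f\rangle$. Apply monotonicity of relative entropy under $\Tr_{R_\pm}$ to the marginal of $f$ and to $Z_\pm$. Since $\Tr_{R_\pm}Z_\pm\le1$, this gives $-\langle f,(\log Z_\pm)f\rangle\ge S(R_\pm|V_\pm)_f$.
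\end{proof}

\subsection{Moving the cuts}

The \emph{windows at} $h$ are the two sets $\{h<\hh_\pm\le h+W\}$. In the next lemma the terms inside the windows are weak, and all other terms may be arbitrarily strong.

\begin{lemma}\label{lem:round}
Let $w\le h\le2\ell_0$. Let $c_x$ be complex numbers with $\re c_x>0$, and suppose $|c_x|^2\le\vartheta\re c_x$ whenever $V_x$ is contained in a window at $h$. Then, for all $f$,
\[
\cQ_h\big(e^{-\sum_xc_xk_x}f\big)\le D^{4\eta}\,\cQ_{h-w}(f).
\]
\end{lemma}

\begin{proof}
By continuity it is enough to treat the product $\big(\prod_x(1-c_xk_x/n)\big)^n=T_1T_2\cdots T_N$ for large $n$. Put $p=\vartheta/n$. On the side $-$, call a tuple \emph{admissible} if
\[
\{\hh\le h+(2i-1)w\}\subset X_i\subset\{\hh\le h+2iw\}\qquad\text{for all }i .
\]
Since $2r\le w$, a support $V_x$ is cut by at most one member $X_i$ of an admissible tuple, and in that case it lies in the window. We then write $\bX^x$ for the tuple with $X_i$ replaced by $X_i\setminus V_x$.

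\step1 We estimate one factor $T=1-c_xk_x/n$. Let $\beta=|c_x|^2/(2\re c_x)$. Then $|1-c_x/\beta|=1$, so $U=1-(c_x/\beta)k_x$ is a contraction, and
\[
T=(1-\beta/n)\,1+(\beta/n)\,U .
\]
For large $n$, $T$ is a contraction. If $V_x$ is not cut, then $Q_\bX(Tf)\le Q_\bX(f)$ by Lemma~\ref{lem:weights}(2).

Suppose that $V_x$ is cut by a member of an admissible tuple $\bX$, so that $\beta\le\vartheta/2$. No member of $\bX^x$ cuts $V_x$, and hence
\[
Q_\bX(Uf)\le Q_{\bX^x}(Uf)\le Q_{\bX^x}(f)=y^2Q_\bX(f),
\]
where $1\le y\le2$ by Lemma~\ref{lem:weights}(3). The triangle inequality gives $Q_\bX(Tf)^{1/2}\le(1+\frac p2(y-1))Q_\bX(f)^{1/2}$. Since $y-1\le2\log y$ on $[1,2]$, we obtain
\begin{equation}\label{eq:one}
Q_\bX(Tf)\le Q_\bX(f)^{1-p}\,Q_{\bX^x}(f)^p .
\end{equation}

\step2 Assign a factor to the side $-$ if its support avoids $V_+$, and otherwise to the side $+$. We define random tuples $\bX_0,\dots,\bX_N$ on the side $-$, starting from the tuple of $Q_h^-$. Suppose $T_j$ belongs to this side and comes from the term $x$. We \emph{mark} step $j$ with probability $p$, independently of the other steps. If it is marked and $V_x$ is cut, we set $\bX_j=\bX_{j-1}^x$ when this tuple is admissible, and $\bX_j=(\emptyset,\dots,\emptyset)$ when it is not. In all other cases $\bX_j=\bX_{j-1}$. The empty tuple cuts nothing and has the largest weight.

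The function $P_j^-=\exp\mathbb E\log Q_{\bX_j}$ is a geometric mean of weights, hence a weight. Step 1 shows that $P_{j-1}^-(T_jf)\le P_j^-(f)$ when $T_j$ belongs to the side $-$. Otherwise $P_j^-=P_{j-1}^-$. Define $P_j^+$ symmetrically. Applying Lemma~\ref{lem:prod} to each factor gives
\begin{equation}\label{eq:chain}
\cQ_h(T_1\cdots T_Nf)\le(P_N^-*P_N^+)(f).
\end{equation}

\step3 We bound the probability that $\bX_N$ is empty. A support removed from $X_i$ meets either $\{\hh>h+2iw\}$ or a support removed from $X_i$ earlier. Admissibility can thus fail only along a chain of distinct marked terms in the window, with consecutive supports intersecting, whose heights span more than $w=2r^2$. Such a chain has at least $r$ terms.

There are at most $b|B|\,b^{2(r-1)}$ chains of length $r$. Each term is marked at least once with probability at most $np=\vartheta$, independently of the other terms. So the probability of failure is at most $b|B|(b^2\vartheta)^r=\eta$.

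For admissible tuples $Q_\bX\le Q^-_{h-w}$, and for the empty tuple $Q_\bX\le D^2Q^-_{h-w}$. Thus $P_N^-\le D^{2\eta}Q^-_{h-w}$. The same holds on the other side, and \eqref{eq:chain} proves the lemma.
\end{proof}

\subsection{An analytic family of evolutions}

In $e^{-tK}$ no term is weak. We realize this operator as the value at $z=0$ of an analytic family which, at each point of the unit circle, is weak in some pair of windows.

\begin{theorem}\label{thm:diff}
In Setting~\ref{set} there is a time $t$ with $c\,\ell^2/(b^3r^4)\le t\le\ell^2$, where $c$ depends only on $q$, such that
\[
\cQ_{\min}(e^{-tK}f)\le D^{4\eta\ell}\,\cQ_{\max}(f)\qquad\text{for all }f .
\]
\end{theorem}

\begin{proof}
Put $J=\lfloor\ell_0/w\rfloor$, $a=2\pi W/\ell_0$, $\tau=\vartheta/(4a)$ and $t=J\tau$. This time satisfies the stated bounds. Let $g_x$ be the minimum of $\min(\hh_-,\hh_+)$ on $V_x$. For $1\le j\le J$ set
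\[
\alpha_{x,j}=\frac{2\pi(g_x-jw)}{\ell_0},\qquad c_{x,j}(z)=\tau\Big(1-\frac{ze^{-i\alpha_{x,j}}}{1+a}\Big),\qquad U_j(z)=e^{-\sum_xc_{x,j}(z)k_x}.
\]
The function $f(z)=U_J(z)\cdots U_1(z)f$ is entire, and $f(0)=e^{-tK}f$.

Let $z=e^{i\alpha}$ with $0\le\alpha<2\pi$, and put $h_j=\lfloor\ell_0\alpha/2\pi\rfloor+jw\le2\ell_0$. We always have $\re c_{x,j}(z)\ge\tau a/(1+a)$. If $V_x$ lies in a window at $h_j$, then $h_j<g_x\le h_j+W$, so $|\alpha-\alpha_{x,j}|\le a$ and $|c_{x,j}(z)|\le2\tau a/(1+a)$. In that case $|c_{x,j}|^2\le4a\tau\re c_{x,j}=\vartheta\re c_{x,j}$. Lemma~\ref{lem:round}, applied with $h=h_j$ to each $U_j(z)$, gives
\[
\cQ_{\min}(f(z))\le\cQ_{h_J}(f(z))\le D^{4\eta J}\cQ_{h_0}(f)\le D^{4\eta\ell}\cQ_{\max}(f).
\]
Now apply Lemma~\ref{lem:max}(1).
\end{proof}

\subsection{Consequence for the ground state}

For a vector $\psi$, we write $\psi_X$ for the marginal of $|\psi\rangle\langle\psi|$ on $X$.

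\begin{proposition}\label{prop:oneshot}
In Setting~\ref{set}, let $K$ have a simple lowest eigenvalue $e_0$, with unit eigenvector $\Xi$ and gap $g$. Let $t$ be as in Theorem~\ref{thm:diff}, and assume
\begin{equation}\label{eq:cond}
gt\ge4\log D,\qquad\ell^2e_0\le1,\qquad\eta\ell\log D\le1 .
\end{equation}
Let $\Pi$ be a spectral projection of $\Xi_A$ with $\|\Pi\,\Xi_A\|\le\mu$. Let $\psi\in\sH_V$ satisfy $\|\psi\|\le1$, $|\langle\Pi\,\Xi,\psi\rangle|\ge\frac12$ and $\psi_{AB}\le1_A\otimes\sigma$ for some $\sigma\ge0$ on $B$. Then, with an absolute constant $C$,
\[
\mu^{-1}\le C(\log D)^4\Tr\sigma .
\]
\end{proposition}

\begin{proof}
\step1 We construct a test vector. Let $|i\rangle$ be an eigenbasis of $\Xi_A$, and let $\psi'$ be $\psi$ with the factor $A$ renamed $R_+$. Put $f_0=\sum_i|i\rangle_{R_-}|i\rangle_A\otimes\psi'$. The partial inner product of $f_0$ with $\Xi$ is the vector in $R_-\otimes R_+$ with coefficient matrix
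\[
T_{ij}=\sum_\nu\overline{\Xi_{i\nu}}\,\psi_{j\nu},
\]
where $\nu$ labels a basis of $BE$. We have $|\Tr\Pi T|\ge\frac12$ and $\|\Pi T\|_2^2\le\mu$.

Let $s_1\ge s_2\ge\cdots$ be the singular values of $\Pi T$, and let $H=1+\log D$. Their sum is at least $\frac12$, so $ks_k\ge1/(2H)$ for some $k\le D$. Since $ks_k^2\le\mu$, it follows that
\begin{equation}\label{eq:sing}
k^3s_k^2\ge\frac{(ks_k)^4}\mu\ge\frac1{16H^4\mu},\qquad ks_k^2\ge\frac1{4H^2D}.
\end{equation}
Choose a contraction $Y$ on $R_-$ such that $YT$ has exactly $k$ nonzero singular values, all equal to $s_k$. Let $f=Yf_0=\phi\otimes\psi'$, where $\phi\in R_-\otimes A$. Its component along $\Xi$ is $\Xi\otimes\chi$, where $\chi$ is maximally entangled of rank $k$ and $\|\chi\|^2=ks_k^2$.

\step2 We claim that $\cQ_{\max}(f)\le\Tr\sigma$. We may assume that $\sigma$ is invertible. The vector $\kappa=\sigma^{-1/2}\psi$ has $\kappa_{AB}\le1$, and hence $\kappa_E\le1$. Let $Z_+$ be $\kappa_{AE}$ with $A$ renamed $R_+$, and let $Z_-=|\phi\rangle\langle\phi|$. Both satisfy $\Tr_{R_\pm}Z_\pm\le1$, and $f$ lies in their supports. With inverses taken on the supports, $\langle\phi,Z_-^{-1}\phi\rangle=1$. The Schmidt decomposition of $\kappa$ across $B|AE$ gives
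\[
\langle\psi',Z_+^{-1}\psi'\rangle=\langle\kappa,(\sigma\otimes\kappa_{AE}^{-1})\kappa\rangle\le\Tr\sigma .
\]
The claim follows by using $(1-\varepsilon)Z_\pm+\varepsilon/D$ and letting $\varepsilon\to0$.

\step3 We have $e^{-tK}f=e^{-te_0}(\Xi\otimes\chi+\zeta)$, with $\zeta$ orthogonal to $\Xi\otimes\chi$ and $\|\zeta\|\le e^{-gt}\sqrt D$. By \eqref{eq:cond} and \eqref{eq:sing}, $\|\zeta\|\le2HD^{-3}\|\chi\|$. In the state $\Xi\otimes\chi/\|\chi\|$, both conditional entropies in Lemma~\ref{lem:max}(2) equal $\log k$. By the Alicki--Fannes inequality \cite{AF}, adding $\zeta$ changes them by at most an absolute constant. Hence
\[
\cQ_{\min}(e^{-tK}f)\ge c\,\|\chi\|^2k^2=c\,k^3s_k^2 .
\]
Theorem~\ref{thm:diff} and Step 2 bound the left-hand side by $e^4\Tr\sigma$, and \eqref{eq:sing} completes the proof.
\end{proof}

\section{Proof of the sufficient condition via the spectral gap}\label{sec:gap}

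\subsection{The decoupling estimate}

We use two inputs. The first is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:positive}
Let $\omega$ be a gapped ground state. There are $g_0>0$ and elements $k_x\in\cA$, $x\in\Z^d$, with $0\le k_x\le1$ and $k_x\Omega=0$, such that
\[
\sum_x\omega(a^*k_xa)\ge g_0\big(\omega(a^*a)-|\omega(a)|^2\big)\qquad\text{for all local }a.
\]
Moreover there are $k_x^{(r)}\in\cA_{\{x\}^{+r}}$ with $0\le k_x^{(r)}\le1$ and $\sup_x\|k_x-k_x^{(r)}\|=O(r^{-\infty})$.
\end{lemma}

The second is the quantum asymptotic equipartition property of Tomamichel, Colbeck and Renner \cite{TCR}, with the smoothing parameter fixed.

\begin{theorem}\label{thm:aep}
There are absolute constants $C,n_0$ with the following property. Let $\varrho$ be a state on a finite-dimensional system $AB$ with $\dim A\ge2$, and let $n\ge n_0$. Then there are a subnormalized state $\tilde\varrho$ on $A^nB^n$ and an operator $\sigma\ge0$ on $B^n$ such that $\|\tilde\varrho^{1/2}(\varrho^{\otimes n})^{1/2}\|_1\ge\frac9{10}$, $\tilde\varrho\le1\otimes\sigma$ and
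\[
\log\Tr\sigma\le-nS(A|B)_\varrho+C\sqrt n\,\log\dim A .
\]
\end{theorem}

\begin{theorem}\label{thm:dec}
Every gapped ground state on $\Z^d$ satisfies Assumption~\ref{ass}. The constant depends only on $d$, $q$, $\Delta$, and the range and bound of the interaction.
\end{theorem}

\begin{proof}
We may assume that $m$ is large and $A\ne\emptyset$. Put
\[
\ell=\lceil m^{3/4}\rceil,\qquad n=\lceil m^{1/3}\rceil,\qquad r=\big\lceil m^{1/(7(3d+4))}\big\rceil,\qquad b=(2r+1)^d,
\]
and $Y=A^{+\ell}$. By strong subadditivity it suffices to treat $B=Y\setminus A$. Note that $|Y|$ is bounded by a power of $m$.

\step1 We pass to a finite system. The space $\cA_{Y^{+2r}}\Omega$ is finite-dimensional and has the form $\sH_Y\otimes E$, where $E$ contains the spins of $Y^{+2r}\setminus Y$ as a tensor factor. The compression of $\sum_xk_x$ to this space converges, since $\omega(a^*k_xa)=\omega(a^*[k_x,a])$ is summable for local $a$. It annihilates $\Omega$ and has gap at least $g_0$.

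For $x\in Y^{+r}$, replace $k_x$ by $k_x^{(r)}$. For all other $x$, replace $k_x$ by its normalized partial trace over $Y$. After compression, the latter terms add up to a positive operator on $E$, which we split into finitely many positive contractions. The total change in norm is $O(m^{-\infty})$. The resulting operator therefore has lowest eigenvalue $O(m^{-\infty})$, gap at least $g_0/2$, and a ground vector $\widetilde\Omega$ with $\|\widetilde\Omega-\Omega\|=O(m^{-\infty})$. By the Alicki--Fannes inequality, it suffices to prove \eqref{eq:dec} for $\widetilde\Omega$.

\step2 Take $n$ uncoupled copies of this system. Regard all copies of $A$ as one site and all copies of $E$ as another, and keep the spins in the copies of $B$ as separate sites. Give these spins their distance to $A$ as height. For large $m$ this is an instance of Setting~\ref{set}, with ground vector $\Xi=\widetilde\Omega^{\otimes n}$ and gap at least $g_0/2$. We have
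\[
\log D\le Cm^{4/3},\qquad t\ge c\,m^{3/2-1/7},\qquad e_0,\ \eta=O(m^{-\infty}).
\]
Since $\frac32-\frac17>\frac43$, conditions \eqref{eq:cond} hold for large $m$.

\step3 Apply Theorem~\ref{thm:aep} to $\widetilde\Omega_{AB}$. By Uhlmann's theorem, $\tilde\varrho$ has a purification, on a space possibly larger than $E^{\otimes n}$, whose overlap with $\Xi$ is at least $\frac9{10}$. Project the purifying system onto $E^{\otimes n}$. This gives a vector $\psi$ with the same overlap, with $\|\psi\|\le1$, and with marginal at most $\tilde\varrho\le1\otimes\sigma$.

The variance of $-\log\widetilde\Omega_A$ in the state $\widetilde\Omega$ is at most $Cm^2$. By Chebyshev's inequality there is a spectral projection $\Pi$ of $\widetilde\Omega_A^{\otimes n}$ with $\|(1-\Pi)\Xi\|\le\frac3{10}$, on which the eigenvalues are at most $\mu=\exp(-nS(A)+C\sqrt n\,m)$. Proposition~\ref{prop:oneshot} gives
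\[
nS(A)\le-nS(A|B)+C\sqrt n\,m+C\log m .
\]
Dividing by $n$ proves \eqref{eq:dec}.
\end{proof}

\subsection{Haag duality for strings}

Combining Theorem~\ref{thm:dec} with Lemma~\ref{lem:tube} gives the first main result.

\begin{corollary}\label{cor:duality}
Every periodic gapped ground state on $\Z^d$ satisfies
\[
\dR(\Sigma_\theta(u))\subset\cR(\Sigma_{13\theta}(u))
\]
for all rational $u$ and all $0<\theta\le1/(24d)$.
\end{corollary}

\begin{remark}
The argument also covers disordered systems. Let $\omega$ be a random gapped ground state with a translation-invariant law, and suppose the gap, range and interaction bound are uniform. The proof of Lemma~\ref{lem:tube} applies word for word to the expected entropies. The nonnegative quantities $\varepsilon_n$ of Lemma~\ref{lem:recovery} then tend to zero in mean, hence almost surely along a subsequence. So the inclusion above holds almost surely, simultaneously for all rational $u$ and all rational $\theta$ in the stated range.
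\end{remark}

\section{Point charges and the emergent gauge group}\label{sec:charges}

In this section $d\ge3$, $\omega$ is a periodic gapped ground state, and $\theta_0=1/(24d)$.

\subsection{Reformulations of the selection criterion}

\begin{lemma}\label{lem:crit}
A representation $\lambda$ on a nonzero separable Hilbert space is a point charge if and only if
\begin{equation}\label{eq:asym}
\lim_{r\to\infty}\|\varphi-\omega\|_{(\Sigma\cup\Lambda_r)^c}=0
\end{equation}
for every $\lambda$-normal state $\varphi$ and every string $\Sigma$. In that case $\lambda$ and $\pi$ are unitarily equivalent on the complement of $\Sigma\setminus\Lambda_n$ for every $n$.
\end{lemma}

\begin{proof}
Since $\pi$ is irreducible, every $\cR(X)$ is a factor. Two normal states of a factor representation of a UHF algebra agree asymptotically in norm \cite[Corollary~2.6.11]{BR}. This gives \eqref{eq:asym} for point charges.

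Conversely, assume \eqref{eq:asym}, and let $X$ be the complement of $\Sigma$ or of $\Sigma\setminus\Lambda_n$. Split $\varphi|_{\cA_X}$ into its $\pi$-normal and singular parts. Discarding a matrix factor respects this decomposition, so the singular part has norm at most $\|\varphi-\omega\|_{X\setminus\Lambda_r}$ for every $r$. It therefore vanishes, and $\lambda$ and $\pi$ are quasi-equivalent on $\cA_X$. They are unitarily equivalent if both commutants are infinite factors.

Suppose that $\lambda(\cA_X)'$ is finite. Its trace extends to a $\lambda$-normal state that is tracial on $\cA_{X^c}$. Apply \eqref{eq:asym} to a straight string steep enough to meet $\Sigma$ in a finite set. It shows that $\omega$ is arbitrarily close to the trace on far cubes of any fixed size in $\Sigma$. For the trace, $S(A)+S(A|B)=2|A|\log q$, which contradicts Theorem~\ref{thm:dec}. The same argument applies to $\pi$.
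\end{proof}

In particular, nonzero subrepresentations and finite direct sums of point charges are point charges. The criterion is also automatically uniform in the path.

\begin{lemma}\label{lem:baire}
Let $\varphi$ be a normal state of a point charge, $0<\theta<1$ and $\kappa>0$. There is $r$ such that $\|\varphi-\omega\|_{(\Sigma_\theta(\gamma)\cup\Lambda_r)^c}\le\frac12$ for all $\kappa$-Lipschitz paths $\gamma$.
\end{lemma}

\begin{proof}
The $2\kappa$-Lipschitz paths form a compact space under pointwise convergence. For fixed $r$, the paths that satisfy the inequality form a closed set, because a finite set disjoint from $\Sigma_\theta(\gamma)$ is disjoint from all nearby strings. By \eqref{eq:asym} these closed sets cover the space, so one of them has an interior point. Thus there are $r_0$, $N\ge1$ and $\gamma_0$ such that the inequality holds with $r_0$ for every $2\kappa$-Lipschitz path equal to $\gamma_0$ on $[0,N]$.

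Given a $\kappa$-Lipschitz path $\gamma$, let $\tilde\gamma=\gamma_0$ on $[0,N]$ and
\[
\tilde\gamma(n)=\gamma(n)+\big(\gamma_0(N)-\gamma(N)\big)\max\Big(0,\frac{4N-n}{3N}\Big),\qquad n\ge N .
\]
This path is $2\kappa$-Lipschitz. Its string differs from that of $\gamma$ only inside a cube that does not depend on $\gamma$.
\end{proof}

\subsection{Localization of intertwiners}

For a bounded open convex set $U\subset\R^{d-1}$, consider the cone $\Gamma_U=\{x:x_1>0,\ x_\perp/x_1\in U\}$.

\begin{definition}
A point charge $\rho$ acting on $\sH$ is \emph{localized in} $U$ if $\rho(a)=a$ for all $a\in\cA_{X^c}$, where $X=\Sigma_\theta(u)\setminus\Lambda_n$ with $u\in U$ rational, $\theta\le\theta_0$ and $\Sigma_{13\theta}(u)\setminus\Lambda_n\subset\Gamma_U$. We call $X$ a \emph{support} of $\rho$.
\end{definition}

By Lemma~\ref{lem:crit}, every point charge is equivalent to one with any prescribed support. Corollary~\ref{cor:duality} and \eqref{eq:finite} give
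\begin{equation}\label{eq:loc}
\rho(\cA_X)\subset\dR(X)\subset\cR(\Sigma_{13\theta}(u)\setminus\Lambda_n)\subset\cR(\Gamma_U).
\end{equation}
An intertwiner between two directions lies a priori only in the dual algebra of a union of two strings. Corollary~\ref{cor:duality} does not cover such a union, so a further argument is needed.

\begin{proposition}\label{prop:transport}
If $\rho$ and $\sigma$ are localized in $U$, every intertwiner between them belongs to $\cR(\Gamma_U)$.
\end{proposition}

\begin{proof}
For equal supports this follows from \eqref{eq:loc}. It therefore suffices to treat a unitary $v$ with $v\rho(\cdot)=\sigma(\cdot)v$. Let the supports of $\rho$ and $\sigma$ lie in $\Sigma_\theta(u)$ and $\Sigma_\theta(u')$, with $\theta\le\theta_0$. Put $\cM=\cR(\Gamma_U)$. The set $\{x\in\cM:xv\in\cM\}$ is a weakly closed left ideal, so it equals $\cM p$ for a projection $p\in\cM$. We must show $p=1$. Suppose instead that $p\xi=0$ for a unit vector $\xi$.

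\step1 We bend the string. Let $\chi(s)=\min(1,\max(0,s-1))$ and
\[
\gamma_j(n)=n\big(u'+\chi(n/j)(u-u')\big),\qquad\Sigma_j=\Sigma_\theta(\gamma_j).
\]
These paths are uniformly Lipschitz. They follow $u'$ up to $j$ and follow $u$ from $2j$ on. Choose $r$ so large that $\Gamma_U\cup\Lambda_r$ contains all $\Sigma_j$, as well as $\Sigma_{13\theta}(u)$ and $\Sigma_{13\theta}(u')$. By Lemma~\ref{lem:baire}, applied to $\sigma$ and to $\pi$, we may also assume that the states $\langle\xi,\sigma(\cdot)\xi\rangle$ and $\langle\xi,\cdot\,\xi\rangle$ differ by at most $1$ in norm on $(\Sigma_j\cup\Lambda_r)^c$, for all $j$.

Let $w_j$ be a unitary with $w_j\sigma(a)w_j^*=a$ for $a\in\cA_{\Sigma_j^c}$. Then the vector states of $w_j\xi$ and $\xi$ differ by at most $1$ on $\cR((\Sigma_j\cup\Lambda_r)^c)$, so their fidelity is at least $\frac12$. By Uhlmann's theorem for von Neumann algebras \cite{Alberti}, there is a contraction $y_j\in\dR(\Sigma_j\cup\Lambda_r)$ with $\langle\xi,y_jw_j\xi\rangle\ge\frac12$. Let $x$ be a weak limit point of the sequence $y_jw_j$. Then $x\xi\ne0$.

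\step2 Put $\cM_r=\cR(\Gamma_U\cup\Lambda_r)$. A local operator outside $\Sigma_\theta(u')\cup\Lambda_r$ commutes with $y_jw_j$ for large $j$. So $x\in\dR(\Sigma_\theta(u')\cup\Lambda_r)\subset\cM_r$, by Corollary~\ref{cor:duality} and \eqref{eq:finite}. On the other hand,
\[
y_jw_jv\in\dR\big(\Sigma_\theta(u)\cup\Sigma_j\cup\Lambda_r\big)\subset\cM_r
\]
for the same reasons, because $\Sigma_j\setminus\Sigma_\theta(u)$ is finite. Hence $xv\in\cM_r$.

Now $\cM_r=\cM\otimes\cA_{\Lambda_r\setminus\Gamma_U}$, and $v$ commutes with the second factor. Thus every matrix entry of $x$ lies in $\cM p$. It follows that $x=xp$ and $x\xi=0$, a contradiction.
\end{proof}

\subsection{The symmetric tensor category}

We can now follow \cite{DHR,BF}. Let $\cB$ be the norm closure of the union of the algebras $\cR(\Gamma_U\cup\Lambda_r)$. It contains $\cA$.

A localized charge $\rho$ is equivalent to one whose support avoids a given set $\Gamma_U\cup\Lambda_r$. So it is unitarily implemented on $\cA_{\Gamma_U\cup\Lambda_r}$ and extends normally to the weak closure. These extensions are consistent, and by \eqref{eq:loc} they define an endomorphism of $\cB$, again denoted $\rho$. Intertwiners of representations intertwine the extensions. If $\rho$ is localized in $U$ and $U\cap U'=\emptyset$, then
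\begin{equation}\label{eq:triv}
\rho(y)=y\qquad\text{for all }y\in\cR(\Gamma_{U'}).
\end{equation}

Let $\cC(\omega)$ be the category whose objects are the endomorphisms $\Ad v\circ\rho$, with $\rho$ localized and $v\in\cB$ unitary, and whose morphisms are the intertwiners in $\cB$. By Proposition~\ref{prop:transport}, restriction to $\cA$ is an equivalence from $\cC(\omega)$ to the category of all point charges and their intertwiners.

\begin{theorem}\label{thm:category}
With composition as tensor product, $\cC(\omega)$ is a symmetric $C^*$-tensor category with subobjects, direct sums and simple unit. Its objects that have a conjugate form a symmetric tensor category equivalent to $\operatorname{Rep}(G,z)$, for a compact group $G$ and a central element $z$ with $z^2=1$. The pair $(G,z)$ is unique up to isomorphism.
\end{theorem}

Here $\operatorname{Rep}(G,z)$ is the category of finite-dimensional unitary representations of $G$, whose symmetry is the flip with the sign rule of the grading by $z$.

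\begin{proof}
\step1 We show that $\cC(\omega)$ is closed under composition. Up to unitaries in $\cB$, we may give $\rho$ and $\sigma$ the same support $X$. Then $\rho\sigma$ is trivial on $\cA_{X^c}$. It remains to see that $\rho\sigma|_\cA$ is a point charge.

Fix a string $\Sigma$. Replace $\rho,\sigma$ by equivalent charges localized in disjoint sets, with supports $X_\rho,X_\sigma$. Choose $X_\rho$ so steep and so far out that its thickening in \eqref{eq:loc} avoids $\Sigma$. Let $v$ be a unitary with $v\sigma(a)v^*=a$ on $\cA_{\Sigma^c}$. Then $v\in\dR(\Sigma\cup X_\sigma)$ commutes with $\rho(\cA_{X_\rho})$. For local $a_1\in\cA_{X_\rho}$ and $a_2\in\cA_{(\Sigma\cup X_\rho)^c}$, equations \eqref{eq:loc} and \eqref{eq:triv} give
\[
v\,\rho\sigma(a_1a_2)\,v^*=v\rho(a_1)\sigma(a_2)v^*=\rho(a_1)a_2=\rho(a_1a_2).
\]
So on $\cA_{\Sigma^c}$ the representation $\rho\sigma$ is equivalent to $\rho$, and hence to $\pi$.

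The tensor product of $s:\rho\to\rho'$ and $t:\sigma\to\sigma'$ is $s\otimes t=s\rho(t)$. Subobjects and direct sums exist by Lemma~\ref{lem:crit} and Proposition~\ref{prop:transport}. The unit is simple since $\pi$ is irreducible.

\step2 We construct the symmetry. Let $U,U'$ be disjoint. Charges localized in $U$ commute with charges localized in $U'$, by \eqref{eq:loc} and \eqref{eq:triv}. If $s$ intertwines two charges in $U$ and $t$ intertwines two charges in $U'$, then Proposition~\ref{prop:transport} and \eqref{eq:triv} give
\begin{equation}\label{eq:comm}
s\otimes t=st=ts=t\otimes s .
\end{equation}
For objects $\rho,\sigma$, choose unitaries $v$ and $w$ that carry them to charges localized in $U$ and $U'$. Put
\[
\epsilon(\rho,\sigma)=(w\otimes v)^*(v\otimes w):\rho\sigma\to\sigma\rho .
\]
By \eqref{eq:comm}, this does not depend on $v,w$ and is natural in $\rho,\sigma$. The hexagon identities follow by carrying both factors of a product to the same support.

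The operator $\epsilon(\rho,\sigma)$ does not change when $U$ and $U'$ shrink. It therefore defines a locally constant function on ordered pairs of distinct points of $\R^{d-1}$. For $d\ge3$ this space is connected, so the function is constant. Interchanging $U$ and $U'$ gives $\epsilon(\sigma,\rho)\epsilon(\rho,\sigma)=1$.

\step3 The objects with a conjugate are closed under tensor products, subobjects, direct sums and conjugation. The Doplicher--Roberts theorem \cite{DR} states that a symmetric $C^*$-tensor category with these properties and a simple unit is equivalent to $\operatorname{Rep}(G,z)$, for a pair $(G,z)$ that is unique up to isomorphism.
\end{proof}

\subsection{Invariance within a phase}

\begin{theorem}\label{thm:phase}
Let $\omega$ and $\omega'=\omega\circ\alpha$ be periodic gapped ground states, with $\alpha$ quasi-local. Then $\cC(\omega)$ and $\cC(\omega')$ are equivalent as symmetric $C^*$-tensor categories. In particular, they have the same pair $(G,z)$.
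\end{theorem}

\begin{proof}
We use $\pi\circ\alpha$ as the GNS representation of $\omega'$, and show that the two categories are then equal. Averaging over the unitaries of one site at a time gives, for $a\in\cA_X$,
\begin{equation}\label{eq:tails}
\dist\big(\alpha^{\pm1}(a),\cA_{Y^c}\big)\le\delta(X,Y)\|a\|,\qquad\delta(X,Y)=\sum_{y\in Y}f(\dist(y,X)).
\end{equation}
The approximants have norm at most $\|a\|$, so the estimate passes to weak closures by Kaplansky's density theorem.

\step1 Take $X=(\Sigma_\theta(\gamma)\cup\Lambda_{2r})^c$ and $Y=\Sigma_{\theta/2}(\gamma)\cup\Lambda_r$. Then $\delta(X,Y)\to0$ as $r\to\infty$. By Lemma~\ref{lem:crit}, $\lambda$ is a point charge of $\omega$ if and only if $\lambda\circ\alpha$ is one of $\omega'$.

Next take $X=\Gamma_U\cup\Lambda_r$ and $Y^c=\Gamma_{U'}\cup\Lambda_{r'}$, with $\overline U\subset U'$ and $r'\to\infty$. Again $\delta(X,Y)\to0$. So both states have the same algebra $\cB$. The same approximation shows that an endomorphism of $\cB$ which is normal on the cone algebras of one state is normal on those of the other.

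\step2 Fix $\lambda$ and a rational $u$, and put
\[
X_n=\Sigma_{\theta_0/2}(u)\setminus\Lambda_{2n},\qquad Z_n=\Sigma_{\theta_0}(u)\setminus\Lambda_n .
\]
Let $\rho_n\in\cC(\omega)$ and $\rho_n'\in\cC(\omega')$ represent $\lambda$ and $\lambda\circ\alpha$, both with support $X_n$. There is a unitary $v_n$ with $\rho_n'=\Ad v_n\circ\rho_n$ on $\cA$. The endomorphism $\rho'_n$ is trivial on $\alpha(\cA_{X_n^c})$. So \eqref{eq:tails} gives $\|v_nav_n^*-a\|\le2\delta_n\|a\|$ for $a\in\cA_{Z_n^c}$, where $\delta_n=\delta(Z_n^c,X_n)\to0$. Average $v_n$ over the unitary groups of finite subsets of $Z_n^c$ and take a weak limit. This shows that $v_n$ lies within $2\delta_n$ of
\begin{equation}\label{eq:near}
\dR(Z_n)\subset\cR\big(\Sigma_{13\theta_0}(u)\setminus\Lambda_n\big)\subset\cB .
\end{equation}
By Proposition~\ref{prop:transport}, the operators $v_n$ differ from each other by left and right multiplication with unitaries of $\cB$. Their distance to $\cB$ is therefore independent of $n$, so it is zero. By normality, $\rho_n'=\Ad v_n\circ\rho_n$ on all of $\cB$. Hence the two categories have the same objects, morphisms and tensor product.

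\step3 Let $\epsilon,\epsilon'$ be the two symmetries. Apply Step 2 to a second charge and a different direction, obtaining $\sigma_n'=\Ad w_n\circ\sigma_n$. For large $n$ we have $\epsilon(\rho_n,\sigma_n)=1=\epsilon'(\rho_n',\sigma_n')$. By naturality,
\[
\epsilon(\rho_n',\sigma_n')=w_n\sigma_n(v_n)\rho_n(w_n)^*v_n^*,
\]
and this tends to $1$ in norm by \eqref{eq:near} and \eqref{eq:triv}. But $\|\epsilon(\rho,\sigma)-\epsilon'(\rho,\sigma)\|$ depends only on the equivalence classes of $\rho$ and $\sigma$. So $\epsilon=\epsilon'$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:positive}}\label{app}

The filtering below is due to Kitaev \cite[Appendix~D]{Kitaev}, and the passage to absolute values is from \cite{OpenAI}. We give the argument in infinite volume.

Assign each term $\Phi(X)$ to a site of $X$. Let $h_x$ be the sum of the terms assigned to $x$, minus its expectation in $\omega$. Let $\tau_t$ be the dynamics. Choose a real Schwartz function $F$ with $\int F=1$ whose Fourier transform is supported in $(-\Delta,\Delta)$, and set
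\[
\tilde h_x=\int F(t)\,\tau_t(h_x)\,dt .
\]
The gap and $\omega(h_x)=0$ give $\tilde h_x\Omega=0$. By the Lieb--Robinson bound \cite{NSY}, the normalized partial trace $\tilde h_x^{(r)}$ of $\tilde h_x$ onto $\{x\}^{+r}$ satisfies $\sup_x\|\tilde h_x-\tilde h_x^{(r)}\|=O(r^{-\infty})$.

For local $a$, the same bound gives $\sum_x\|[h_x,\tau_{-t}(a)]\|\le C_a(1+|t|)^d$. It also identifies the sum of these commutators with the closure of $\delta$ applied to $\tau_{-t}(a)$. This closure commutes with the dynamics, so $\sum_x[\tilde h_x,a]=\delta(a)$. Consequently
\[
\sum_x\omega(a^*|\tilde h_x|a)\ge\sum_x\omega(a^*\tilde h_xa)=\sum_x\omega(a^*[\tilde h_x,a])=\omega(a^*\delta(a)).
\]
Let $J=1+\sup_x\|\tilde h_x\|$, $k_x=|\tilde h_x|/J$, $k_x^{(r)}=|\tilde h_x^{(r)}|/J$ and $g_0=\Delta/J$. The gap inequality follows from \eqref{eq:gap}. The locality estimate follows from $\||a|-|b|\|\le\|a^2-b^2\|^{1/2}$ for self-adjoint $a,b$. \qed

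\end{document}
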